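\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cL}{\mathcal L}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
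\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{$\lambda$-ring structures on polynomial rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the $\lambda$-ring structures on $\Z[x_1,\dots,x_n]$ for every $n$,
and show that a smooth projective $\Lambda$-scheme over $\Z$ is toric.
\end{abstract}

\maketitle

The representation ring of a simply connected compact Lie group is both a
$\lambda$-ring and a polynomial ring. The problem of finding all $\lambda$-ring
structures on $\Z[x_1,\dots,x_n]$ was solved for $n=1$ by Clauwens \cite{Cl}, who
deduced from Ritt's work on commuting polynomials that there are exactly two.
Borger proposed extending this result, and asked whether the number is still finite
when $n=2$; see \cite[2.5]{B}. Our purpose is to solve the problem for every $n$.
The structures correspond to integer matrices which consist of an $r\times r$ Cartan
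matrix followed by $n-r$ non-positive columns (Theorem \ref{main}). For $n=2$ there
is one infinite family, and there are five other structures.

In Borger's geometry, a $\Lambda$-structure on a scheme is descent data to the field
with one element. We show that a smooth projective scheme over $\Z$ admits such a
structure only if it is toric, and we list the structures on projective space. For
these schemes we also give a correct form of the formula $\#X(\F_1)=\chi(X)$, as
asked for in the introduction of \cite{B}.

The method comes from Mazza and Weibel \cite{MW}. They showed that the vanishing of
Hankel determinants is a finiteness condition in a $\lambda$-ring, and that over a
domain it produces line elements, read off from the zeros and poles of
$\lambda_t(x)$. Here no such condition is given. We force a Hankel matrix to have
finite rank by means of the product formula, and then recover a root system from the
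zeros and poles.

That $\Lambda$-schemes of finite type should have a toric origin was predicted in
\cite{B}, and proved for reduced $\lambda$-rings of finite rank by Borger and de Smit
\cite{BdS}. The closest result in higher dimension is due to Ji, Xie and Zhang
\cite{JXZ}, extending \cite{DZ}. They show that if an endomorphism of affine space
extends to projective space with degree at least $2$, and has a dense set of
cyclotomic preperiodic points, then over $\Qb$ an iterate is a quotient of an
endomorphism of a torus. We cannot start from this, because nothing is known in
advance about the degrees of the Adams operations or their behaviour at infinity.

In Section~1 we construct the examples and state the classification. Sections~2
and~3 produce line elements in a formal neighbourhood of a suitable point, and
Section~4 uses Hankel determinants to show that they are algebraic. The
classification is completed in Section~5, and projective schemes are treated in
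Section~6.

\subsection*{Notation}
All $\lambda$-rings are special. By \cite{W}, a $\lambda$-structure on a torsion-free
ring $R$ amounts to commuting endomorphisms $\psi^p$, one for each prime $p$, with
$\psi^p(x)\equiv x^p \pmod{pR}$. Their composites are the Adams operations $\psi^n$.
A $\Lambda$-structure on a flat scheme over $\Z$ is likewise a commuting family of
Frobenius lifts $\psi_p$. We write $\sigma_n$ for the automorphism
$\zeta\mapsto\zeta^n$ of a cyclotomic field. ``Almost all'' means all but finitely
many.

\section{Polynomial $\lambda$-rings}

By a {\it toric pair} $(P,G)$ we mean a monoid $P=C\cap M$, where $M$ is a lattice and
$C$ is a rational polyhedral cone spanning $M\otimes\mathbb R$, together with a finite
group $G$ of automorphisms of $P$. The monoid ring $\Z[P]$ has a basis of line
elements $q^\mu$, $\mu\in P$. The invariants $\Z[P]^G$ form a $\lambda$-subring, with
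the orbit sums as a basis.

Suppose that $G$ is generated by reflections. Choose a chamber, and call its elements
dominant. Its walls are defined by primitive elements
$\alpha_1^\vee,\dots,\alpha_r^\vee$ of $\Hom(M,\Z)$ which are non-negative on it.
Because these are primitive, the simple reflections have the form
$\mu\mapsto\mu-\alpha_i^\vee(\mu)\alpha_i$ with $\alpha_i\in M$. The $\alpha_i$ are
the simple roots of a root system with Weyl group $G$. Write $\nu\le\mu$ if
$\mu-\nu\in\sum\N\alpha_i$. It is standard that for dominant $\mu\in M$ we have
$g\mu\le\mu$ for all $g\in G$, and that the dominant $\nu\le\mu$ are finite in number
and lie in the convex hull of $G\mu$.

Let $P_+$ be the monoid of dominant elements of $P$. The following argument is
Bourbaki's \cite[VI.3]{Bou}; the case $P=M$ is due to Lorenz \cite{Lo}, and a version
for projective toric varieties is in \cite{CGS}.

\begin{Lemma}\label{lorenz}
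If $G$ is generated by reflections, then $\Z[P]^G\cong\Z[P_+]$ as rings.
\end{Lemma}

\begin{proof}
Let $\varpi_i\in\sum\Q\alpha_j$ be the fundamental weights, and let $x_i$ be the orbit
sum of $\varpi_i$ in $\Z[M\otimes\Q]$. Write $\mu\in P_+$ as
$\mu_0+\sum\mu_i\varpi_i$, with $\mu_i=\alpha_i^\vee(\mu)$ and $\mu_0$ fixed by $G$.
Set $x^\mu=q^{\mu_0}\prod x_i^{\mu_i}$, so that $x^{\mu+\nu}=x^\mu x^\nu$. Then
$x^\mu$ is the orbit sum of $\mu$ plus an integral combination of orbit sums of
dominant $\nu<\mu$. These $\nu$ lie in $M$ and in $C$, hence in $P_+$. By
triangularity, the $x^\mu$ form a basis of $\Z[P]^G$.
\end{proof}

\begin{Definition}\label{datum}
A {\it Cartan datum} of size $n$ is an $r\times n$ integer matrix $A$, with
$0\le r\le n$, whose first $r$ columns form a Cartan matrix of finite type (possibly
decomposable) and whose remaining entries are $\le0$. Two data are {\it equivalent} if
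they differ by a permutation of $\{1,\dots,n\}$ preserving $\{1,\dots,r\}$, applied to
both rows and columns.
\end{Definition}

Given $A$, let $M=\Z^n$ with standard basis $e_j$, and let $\alpha_i$ be the $i$th row
of $A$. The reflections $\mu\mapsto\mu-\mu_i\alpha_i$ generate a finite Weyl group
$G$. If $\mu$ is dominant and $j>r$, then $g\mu\le\mu$ implies $(g\mu)_j\ge\mu_j$.
Hence
\[
P=G\cdot\N^n=\{\mu\in M: (g\mu)_j\ge0\text{ for all $g\in G$ and all $j>r$}\}.
\]
Thus $(P,G)$ is a toric pair with $P_+=\N^n$. By Lemma \ref{lorenz}, the
$\lambda$-ring $R_A=\Z[P]^G$ is the polynomial ring on the orbit sums $x_j$ of the
$e_j$. The element $\psi^k(x_j)$ is the orbit sum of $ke_j$. When $r=n$, $R_A$ is the
representation ring of a simply connected group, and the $\psi^k$ are the Chebyshev
maps of \cite{Ves}.

\begin{Theorem}\label{main}
The map $A\mapsto R_A$ is a bijection from equivalence classes of Cartan data of size
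$n$ to isomorphism classes of $\lambda$-rings whose underlying ring is
$\Z[x_1,\dots,x_n]$.
\end{Theorem}

\begin{Example}
For $n=1$ we recover Clauwens' two structures, $\Z[q]$ and $\Z[q+q^{-1}]$. For $n=2$,
the case $r=0$ gives $\Z[q_1,q_2]$, and $r=2$ gives the representation rings of types
$A_1\times A_1$, $A_2$, $B_2$ and $G_2$. For $r=1$ and $A=(2,-b)$ we get $\Z[x,y]$ with
\[
\lambda_t(x)=1+xt+y^bt^2,\qquad\lambda_t(y)=1+yt\qquad(b=0,1,2,\dots).
\]
So the answer to Borger's question is no. The family is elementary; the substance of
the theorem is that the list is complete.
\end{Example}

Here is the combinatorial part of the proof.

\begin{Proposition}\label{comb}
Let $(P,G)$ be a toric pair.

(a) If $\Q[P]^G$ is regular at the point where all $q^\mu=1$, then $G$ is generated by
reflections.

(b) If $\Z[P]^G\cong\Z[x_1,\dots,x_n]$ as a ring, then $(P,G)$ comes from a Cartan
datum of size $n$, which is unique up to equivalence.
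\end{Proposition}

\begin{proof}
In logarithmic coordinates, the completed local ring in (a) is the ring of
$G$-invariant power series on a faithful rational representation of $G$. So (a)
follows from the Chevalley--Shephard--Todd theorem.

In case (b), $\Z[P_+]$ is a polynomial ring by (a) and Lemma \ref{lorenz}. Hence $P_+$
has no non-trivial units, and $\Q[P_+]$ is regular at its vertex. It follows that
$P_+$ is freely generated by a basis $e_1,\dots,e_n$ of $M$. Let $C_+$ be the cone
spanned by the $e_j$.

The interior of $C$ contains a point fixed by $G$, and near this point $C_+$ agrees
with the chamber. So each wall supports a facet of $C_+$, and after renumbering
$\alpha_i^\vee$ is the $i$th coordinate for $i\le r$. Let $A$ be the matrix with rows
$\alpha_i$; its first $r$ columns form a Cartan matrix. If $j>r$, the relative
interior of the facet $\mu_j=0$ lies in the open chamber, where $C$ and $C_+$ agree.
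By convexity $\mu_j\ge0$ on all of $C$. Since $e_i-\alpha_i\in Ge_i\subset C$, the
$j$th entry of $\alpha_i$ is $\le0$. Thus $A$ is a Cartan datum and $P=G\cdot\N^n$.
The only choices were the numbering and the chamber, and $G$ is transitive on chambers.
\end{proof}

\section{Teichm\"uller points}

\begin{Definition}
A $\lambda$-ring is {\it admissible} if it is a normal domain, finitely generated as a
ring, in which no prime number is invertible.
\end{Definition}

The rings $\Z[P]^G$ are admissible. Until the end of Section~5 we fix an admissible
$R$, of transcendence degree $d$ over $\Q$. We set $X=\Spec R$, and write $\psi_n$ for
the endomorphism of $X$ defined by $\psi^n$.

Each fibre $X_{\F_p}$ is non-empty of pure dimension $d$. By counting dimensions, the
closure in $X$ of a proper closed subset of $X_\Q$ contains no component of
$X_{\F_p}$. Since the kernel of $\psi^p$ lies in the radical of $pR$, it follows that
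every $\psi^n$ is injective. Thus $\psi_n$ is dominant and generically \'etale.

Let $W=W(\overline\F_p)$, with Frobenius $\varphi$. By the universal property of Witt
vectors, each $\bar b\in X(\overline\F_p)$ has a unique lift $b\in X(W)$ with
$\psi_p(b)=\varphi(b)$. We call $b$ a {\it Teichm\"uller point} at $p$. This
construction applies to any torsion-free ring with a Frobenius lift at $p$.

\begin{Lemma}\label{teich}
(a) The Teichm\"uller points at $p$ are Zariski dense. Each is defined over a number
field, and has a finite orbit under the $\psi_n$.

(b) A point $b\in X(\overline\Z_p)$ which is periodic under $\psi_p$ is a
Teichm\"uller point.
\end{Lemma}

\begin{proof}
Density follows from the remark on closures above. If $\bar b$ is defined over
$\F_{p^s}$, then $\psi_p^s(b)=\varphi^s(b)=b$. All the $\psi_n(b)$ are Teichm\"uller
points with reductions in the finite set $X(\F_{p^s})$. The identity $y^{p^s}=y$ holds
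in $b(R)/p\,b(R)$, so this non-zero ring is finite and $b(R)$ is algebraic over $\Z$.

For (b), suppose $\psi_p^s(b)=b$. Then the reduction of $b$ is defined over
$\F_{p^s}$, and its Teichm\"uller lift $b'$ is also fixed by $\psi_p^s$. Let
$\epsilon=\max_x|b(x)-b'(x)|<1$ be the distance between $b$ and $b'$. Since
$\psi^p(x)\in x^p+pR$, the distance between $\psi_p(b)$ and $\psi_p(b')$ is at most
$\max(\epsilon^p,|p|\epsilon)$. By periodicity, $\epsilon=0$.
\end{proof}

The next argument is that of \cite[\S2]{BdS}.

\begin{Lemma}\label{cyclo}
(a) Let $b\in X(\Qb)$. Suppose that, for each prime $p\nmid N$, $b$ is integral at all
places over $p$ and periodic under $\psi_p$. Then $b$ is defined over
$\Q(\mu_{N^\infty})$, and $\psi_n(b)=\sigma_n(b)$ for all $n$ prime to $N$.

(b) A finite subset of $X(\Qb)$ which is stable under almost all $\psi_p$ is permuted
by almost all $\psi_p$. In particular, (a) applies to every Teichm\"uller point, for a
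suitable $N$.
\end{Lemma}

\begin{proof}
By Lemma \ref{teich}(b), $b$ and its conjugates are Teichm\"uller points at every place
over $p\nmid N$. So the field they generate is unramified at $p$, and any Frobenius
element over $p$ acts on them as $\psi_p$ does. As $\psi_p$ commutes with the Galois
action, these Frobenius elements are central. The theorems of Chebotarev and
Kronecker--Weber now give (a). In (b), for almost all $p$ the points are integral and
have distinct reductions at a place over $p$, and $\psi_p$ acts injectively on
reductions.
\end{proof}

To apply this lemma to infinitely many points at once, we need to control their
denominators.

\begin{Proposition}\label{finite}
For each prime $\ell$ there is a dense open $U\subset X$ over which all the iterates
of $\psi_\ell$ are finite.
\end{Proposition}

\begin{proof}
Set $f=\psi^\ell$, and let $S\subset R$ be the integral closure of $f(R)$ in
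$\Frac R$. It is finite over $f(R)$, has fraction field $\Frac R$, and is stable under
all $\psi^p$. There are finitely many height one primes $\fe$ of $S$ with
$R\not\subset S_\fe$; call them {\it missing}. As $S$ is normal, $R$ and $S$ agree at
every prime of $S$ containing no missing prime. Inverting an integer, we may assume
that no missing prime contains a prime number.

Let $v$ be the valuation of a missing prime $\fe$. We claim that $v\circ\psi^p=pv$ for
almost all $p$. Choose $e\in\fe$ and $c\in S\setminus\fe$ such that $e$ generates
$\fe S[1/c]$ and $R[1/c]=S[1/ce]$. For almost all $p$, the element $ce$ is not a zero
divisor on $S/pS$, and $p$ is not invertible in $(S/\fe)[1/c]$. The first condition
gives $S\cap pR=pS$, so $\psi^p$ lifts Frobenius on $S$. The second gives a prime
$\fm$, minimal over $(p,e)$ and not containing $c$. Then $\psi^p$ acts on the
two-dimensional local ring $D=S_\fm$, and also on $D[1/e]$, which is the corresponding
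localization of $R$. Hence $\psi^p(e)$ is invertible in $D[1/e]$, so it is a unit of
$D$ times some $e^k$. Reducing modulo $p$ shows that $k=p$. The prime
$(\psi^p)^{-1}(eD)$ contains $e$ but not $p$, so it equals $eD$. The claim follows.

Fix a prime $p$ for which the claim holds for all missing $\fe$. For $j\ge1$, the
discrete valuation $v_j=v\circ f^j$ is non-trivial and non-negative on $R$, and
satisfies $v_j\circ\psi^p=pv_j$. Its centre $\fq\ne0$ is therefore fixed by $\psi_p$.
Comparing the minimal values of $v_j$ on $\fq$ and on $\psi^p(\fq)$, we see that
$\psi^p(\fq)$ does not generate $\fq R_\fq$. So $\psi_p$ is ramified at $\fq$.

Let $Z$ be the closure of all these centres, for all $\fe$ and $j$. It lies in the
ramification locus of $\psi_p$, so its complement $U$ is dense. Since $Z$ contains the
centres of the $v_1$, the map $\psi_\ell$ is finite over $U$. Since
$\psi_\ell(Z)\subset Z$, we have $\psi_\ell^{-1}(U)\subset U$, and so the same holds
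for every iterate.
\end{proof}

\section{Local line elements}

We begin with a form of Dwork's lemma. Part (b) gives the canonical coordinates of an
ordinary Frobenius lift, as in \cite[Ch.\,III]{Mo}.

\begin{Lemma}\label{dwork}
Let $O$ be a torsion-free ring and let $I=(u_1,\dots,u_d)\subset O[[u]]$. Let $\phi$
be a Frobenius lift at $p$ on $O[[u]]$ which preserves $O$ and $I$.

(a) Suppose that $q\in O[1/p][[u]]$ has constant term $1$, has linear term defined over
$O$, and satisfies $\phi(q)=q^p$. Then $q\in O[[u]]$.

(b) If $O$ is $p$-adically complete, each $\bar w\in I/I^2$ with $\phi(\bar w)=p\bar w$
is the linear term of a unique $q\in1+I$ with $\phi(q)=q^p$.
\end{Lemma}

\begin{proof}
We have $\phi(I)\subset pI+I^2$, so $\phi$ is divisible by $p^k$ on $I^k/I^{k+1}$.
Suppose that $q_0\in1+I$ solves the equation modulo $I^k$, where $k\ge2$. Then
$\phi(q_0)-q_0^p=p\eta$ with $\eta\in I^k$. For $\epsilon$ homogeneous of degree $k$,
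the series $q_0+\epsilon$ solves the equation through degree $k$ just when
$\epsilon-\phi(\epsilon)/p=\eta$ in degree $k$. The operator $\phi/p$ is divisible by
$p$ in this degree. Hence any solution $\epsilon$ over $O[1/p]$ is defined over $O$,
and there is exactly one if $O$ is complete. Both parts follow by induction on $k$.
\end{proof}

\begin{Proposition}\label{scalar}
There are an integer $m$ and a smooth point $a\in X(\Q(\mu_m))$ such that
$\psi_n(a)=\sigma_n(a)$ for $n$ prime to $m$, and such that for $n\equiv1\pmod m$ the
map $\psi_n$ acts on the cotangent space at $a$ as multiplication by $n$.
\end{Proposition}

\begin{proof}
Choose an open $V\subset X$, smooth over $\Z$, with \'etale coordinates
$y_1,\dots,y_d\in R$. Choose a prime $\ell$ with $V_{\F_\ell}\ne\emptyset$, and let $U$
be as in Proposition \ref{finite}. Write $\psi^\ell(y_i)=y_i^\ell+\ell z_i$, and set
\[
\omega_i=\ell^{-1}d\psi^\ell(y_i)=y_i^{\ell-1}dy_i+dz_i.
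\]
The form $\omega_1\wedge\dots\wedge\omega_d$ differs from
$(y_1\cdots y_d)^{\ell-1}dy_1\wedge\dots\wedge dy_d$ by an exact form. The latter is
not exact at any generic point of $V_{\F_\ell}$, since the $y_i$ form an $\ell$-basis
there. So we may choose $\bar a\in V(\overline\F_\ell)$ at which the $\omega_i$ are
independent, and whose Teichm\"uller lift $a$ lies in $U_\Q$.

Let $W=W(\overline\F_\ell)$. The completion of $R\otimes W$ along $a$ is $W[[u]]$, with
$u_i=y_i-a(y_i)$, and it carries the Frobenius lift $\phi=\psi^\ell\otimes\varphi$. By
the choice of $\bar a$, the semilinear operator $\phi/\ell$ on $I/I^2$ is bijective.
By Lang's theorem it has a basis of fixed vectors. By Lemma \ref{dwork}(b), the group
$L=\{q\in1+I:\phi(q)=q^\ell\}$ is a free $\Z_\ell$-module, with a basis
$q_1,\dots,q_d$ such that $W[[u]]=W[[q_1-1,\dots,q_d-1]]$.

For $\zeta\in\mu_{\ell^\infty}^d$, let $b_\zeta$ be the point of $X$ at which
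$q_i=\zeta_i$. These points are distinct, and $b_1=a$. If $\psi_n(a)=a$, then
$\psi^n\otimes1$ commutes with $\phi$, so it acts on $L$ by a matrix $B(n)$ over
$\Z_\ell$. The same matrix gives its action on $I/I^2$, and
\[
\psi_n(b_\zeta)=b_{B(n)\zeta}.
\]
Choose $s\ge1$ with $\psi_\ell^s(a)=a$. Then $B(\ell^s)\equiv0\pmod\ell$, so each
$b_\zeta$ is an iterated preimage of $a$ under $\psi_\ell$. By Proposition
\ref{finite}, the $b_\zeta$ are algebraic, and there is a single integer $N$, divisible
by $\ell$, away from which all of them are integral.

Let $\Sigma$ be the preimage under $\psi_\ell^s$ of the Galois orbit of $a$. This set
is finite, and contains the $b_\zeta$ with $\zeta^\ell=1$. By Lemma \ref{cyclo} we may
enlarge $N$ so that, for every $p\nmid N$, we have $\psi_p(a)=\sigma_p(a)$ and
$\psi_p$ permutes $\Sigma$. For such $p$, some $\psi_{p^k}$ with $k\ge1$ fixes $a$. The
matrix $B(p^k)$ is injective on $\mu_\ell^d$, hence invertible. So every $b_\zeta$ is
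periodic under $\psi_p$. By Lemma \ref{cyclo}(a), all the $b_\zeta$ are defined over
$\Q(\mu_{N^\infty})$, and $\sigma_n(b_\zeta)=\psi_n(b_\zeta)$ for $n$ prime to $N$.

Let $\Gamma$ be the stabilizer of $a$ in
$\Gal(\Q(\mu_{N^\infty})/\Q)=\prod_{p\mid N}\Z_p^\times$. It is open, and the
$\sigma_n$ are dense. Hence $\Gamma$ acts on the $b_\zeta$ through a continuous
homomorphism $\rho:\Gamma\to GL_d(\Z_\ell)$, with $\rho(\sigma_n)=B(n)$. An element $u$
of the inertia group $\Z_\ell^\times$ sends $b_\zeta$ to $b_{\zeta^u}$, because the
$q_i$ are defined over $W$. Thus $\rho(u)=u$. The product of the other factors has an
open subgroup of order prime to $\ell$, while $GL_d(\Z_\ell)$ has an open pro-$\ell$
subgroup. So $\rho$ is trivial on an open subgroup of that product. Therefore $B(n)=n$
whenever $n\equiv1$ modulo a sufficiently high power $m$ of $N$.
\end{proof}

We may replace $m$ by any multiple, and we arrange that $4\mid m$. Set
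$K=\Q(\mu_m)$ and $O=\Z[1/m,\mu_m]$.

\begin{Proposition}\label{expand}
For suitable $m$ there is an injective ring homomorphism
\[
R\to O[[q_1-1,\dots,q_d-1]],\qquad x\mapsto F_x,
\]
under which $\psi^n$, for $n$ prime to $m$, acts by $\sigma_n$ on $O$ and by
$q_i\mapsto q_i^n$. As a power series in the variables $w_i=\log q_i$, each $F_x$ has
positive radius of convergence at the places of $K$ dividing $m$, and is entire at the
archimedean places.
\end{Proposition}

\begin{proof}
Enlarge $m$ so that $a\in V(O)$. The completion of $R\otimes O$ along $a$ is $O[[u]]$,
and $R$ injects into it because $R$ is a domain. For $n$ prime to $m$, let $\psi^n$ act
on it as $\psi^n\otimes\sigma_n$. By Proposition \ref{scalar}, the operators
$\psi^n/n$ define a semilinear action of $\Gal(K/\Q)$ on $(I/I^2)\otimes K$. By Galois
descent there is a basis $\bar w_i$ with $\psi^n\bar w_i=n\bar w_i$. Enlarging $m$
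again, we may assume that it is an $O$-basis of $I/I^2$.

Set $n_0=m+1$. The $K$-linear operator $\psi^{n_0}$ acts as $n_0^k$ on $I^k/I^{k+1}$.
So $\bar w_i$ lifts to a unique $w_i\in K[[u]]$ with $\psi^{n_0}w_i=n_0w_i$. By
uniqueness, $\psi^nw_i=nw_i$ for all $n$ prime to $m$. Thus $q_i=\exp(w_i)$ satisfies
$\psi^nq_i=q_i^n$. Applying Lemma \ref{dwork}(a) to $O\otimes\Z_{(p)}$ for each
$p\nmid m$, we find that $q_i\in O[[u]]$. Hence $O[[u]]=O[[q-1]]$, and we let $F_x$ be
the expansion of $x$.

Write $u=\Phi(w)$, and let $g$ be the expansion of $\psi_{n_0}$ in the coordinates $u$.
Then
\[
\Phi(n_0w)=g(\Phi(w)).
\]
By the implicit function theorem, $g$ and the elements of $R$ are convergent series in
$u$ at every place $v$. So for local convergence it suffices to consider $\Phi$. If $v$
is archimedean, $\Phi$ converges by Poincar\'e's linearization theorem, since the
linear part of $g$ is the scalar $n_0>1$.

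Suppose that $v\mid m$, and let $\Phi_k$ be the part of $\Phi$ of degree $k$. After
rescaling $u$ and $w$, we may assume that $g$ and $\Phi_1$ are $v$-integral. Then
$(n_0^k-n_0)\Phi_k$ is an integral combination of products of components of
$\Phi_{k_1},\dots,\Phi_{k_s}$, with $s\ge2$ and $\sum k_i=k$. We have
$|n_0^k-n_0|_v=|m(k-1)|_v$, and $\prod(k_i-1)!$ divides $(k-2)!$. By induction,
$m^{k-1}(k-1)!\,\Phi_k$ is $v$-integral. So $\Phi$ has positive radius of convergence.

Finally, let $x_1,\dots,x_t$ generate $R$. Each $F_{x_i}(n_0w)$ is a polynomial in the
$F_{x_j}(w)$. So if the $F_{x_j}$ converge on a complex ball, they converge on the ball
$n_0$ times as large. Hence they are entire.
\end{proof}

\section{Hankel determinants}

In \cite{MW}, line elements are obtained from a power series whose large Hankel
determinants vanish. We need a version in several variables, in which the vanishing is
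forced by arithmetic. Playing integrality against an analytic estimate in this way goes
back to Borel \cite{Borel}, and the use of entire uniformizing functions to the
Chudnovskys \cite{CC}.

\begin{Proposition}\label{hankel}
Let $F\in O[[q_1-1,\dots,q_d-1]]$ have the convergence properties of Proposition
\ref{expand}. Then $F$ is a finite sum $\sum c_\mu q^\mu$, with $c_\mu\in K$ and
$\mu\in\Q^d$, where $q^\mu=\exp(\sum\mu_iw_i)$.
\end{Proposition}

\begin{proof}
We may assume $d\ge1$. Consider the Hankel matrix $H=(h_{\alpha\beta})$, indexed by
$\N^d$, given by
\[
F(w+w')=\sum h_{\alpha\beta}\,w^\alpha w'^\beta,\qquad
h_{\alpha\beta}=\frac{\partial^{\alpha+\beta}F(0)}{\alpha!\,\beta!}.
\]
Let $H'$ be the coefficient matrix of the same series with respect to the monomials
$(q-1)^\alpha(q'-1)^\beta$. Its entries lie in $O$, since $q_iq_i'-1$ is an integral
polynomial in $q_i-1$ and $q_i'-1$. Order $\N^d$ linearly, refining the total degree.
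As $(q-1)^\alpha$ is $w^\alpha$ plus terms of higher degree, $H'=THT^t$ with $T$ lower
unitriangular.

Truncate these matrices to indices of degree at most $k$, and let $r$ be the rank of
the truncation of $H$. Let $J$ index those of its rows which are not linear
combinations of earlier rows. By symmetry, $J$ also indexes the columns with this
property. So the minor $\Delta$ of $H$ on $J\times J$ is non-zero. Multiplication by
$T$ on the left changes the rows in $J$ by a unitriangular matrix, and preserves the
linear relations among the columns. Multiplication by $T^t$ on the right then changes
the columns in $J$ by a unitriangular matrix. Hence $\Delta$ is also a minor of $H'$,
and $\Delta\in O$.

Set $s=\sum_{\alpha\in J}|\alpha|$. By hypothesis there is a constant $C$, and for each
$\epsilon>0$ a constant $C_\epsilon$, both independent of $k$, such that
\[
|\Delta|_v\le C^{\,r+2s}\quad(v\mid m),\qquad
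|\Delta|_v\le r!\,C_\epsilon^{\,r}\epsilon^{2s}\quad(v\mid\infty).
\]
At all other places $|\Delta|_v\le1$. Taking $\epsilon$ small, the product formula
gives $1\le r!\,C_1^{\,r}\,2^{-s}$ for a constant $C_1$. But $J$ consists of $r$
distinct elements of $\N^d$, so $s\ge c\,r^{1+1/d}$ for large $r$, with $c>0$. Thus $r$
is bounded independently of $k$, and $H$ has finite rank.

The rows of $H$ are the series $\partial^\alpha F/\alpha!$. So the derivatives of $F$
span a finite-dimensional $K$-vector space $E$. The operator
$\partial_i=q_i\,\partial/\partial q_i$ preserves $O[[q-1]]$, so $E$ has a basis in
this ring. The basis remains independent modulo almost all primes $\fp$ of $O$. If
$\fp$ lies over $p$, then $\partial_i^p$ and $\partial_i$ are derivations modulo $\fp$
which agree on the $q_j$, so they are equal. Hence the matrix $\Theta$ of $\partial_i$
on $E$ satisfies $\Theta^p\equiv\Theta\pmod\fp$ for almost all $\fp$.

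It follows that almost all primes split completely in the field generated by an
eigenvalue of $\Theta$, so the eigenvalues are rational. The nilpotent part of $\Theta$
vanishes modulo almost all $\fp$, so it is zero. Thus $E$ is spanned by simultaneous
eigenvectors of the $\partial_i$ with rational eigenvalues, and these are multiples of
the $q^\mu$.
\end{proof}

We may now regard $R$ as a subring of $K[\Q^d]$. The {\it support} of
$x=\sum c_\mu q^\mu$ is the set of $\mu$ with $c_\mu\ne0$. Let $P$ be the monoid
generated by all the supports, and $M$ the group generated by $P$. Since $R$ is
finitely generated, so is $P$. Comparing transcendence degrees, $M$ has rank $d$ and
$K(M)$ is finite over $\Frac R$.

\begin{Lemma}\label{fatou}
Each $q^\mu$ with $\mu\in P$ is integral over $R$.
\end{Lemma}

\begin{proof}
The integral closure of $R$ in $K(M)$ is an intersection of discrete valuation rings.
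Let $v$ be one of these valuations, and let $x=\sum c_\mu q^\mu\in R$. Then $v$ is
non-negative on
\[
\psi^{1+km}(x)=\sum c_\mu q^\mu\,(q^{m\mu})^k\qquad(k\ge0).
\]
Inverting the Vandermonde matrix of the distinct elements $q^{m\mu}$, we see that
$v(c_\mu q^\mu q^{km\mu})$ is bounded below as $k$ varies. So $v(q^\mu)\ge0$ for $\mu$
in the support of $x$.
\end{proof}

\section{Normal $\lambda$-rings}

So far we have ignored the primes dividing $m$, and allowed cyclotomic coefficients. A
translation by a torsion point removes both defects.

\begin{Proposition}\label{integral}
After multiplying the $q^\mu$ by suitable roots of unity, $R$ is a $\lambda$-subring of
$\Z[P]$.
\end{Proposition}

\begin{proof}
Let $\pi$ be the map from the torus $T=\Hom(M,\Qb^\times)$ to $X(\Qb)$ defined by
$R\subset K[M]$. By Lemma \ref{fatou}, its fibres are finite of bounded size. For
$u\in\widehat\Z^\times=\Gal(\Q^{ab}/\Q)$, let $\pi^u$ be obtained by applying $u$ to
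the coefficients $c_\mu$. If $z$ is a torsion point, then $u$ sends $\pi(z)$ to
$\pi^u(z^u)$.

For a prime $p$, let $\tilde p\in\widehat\Z^\times$ have component $1$ at $p$, and
component $p$ elsewhere. We claim that there is a point $\theta_p\in T$ of $p$-power
order such that, for all $z\in T$ and $u\in\Z_p^\times$,
\begin{equation}\label{shift}
\pi^u(\theta_p^uz)=\pi(\theta_pz),\qquad
\psi_p\pi(\theta_pz)=\pi^{\tilde p}(\theta_pz^p).
\end{equation}
If $p\nmid m$ we take $\theta_p=1$. Suppose that $p\mid m$. Consider the points
$b\in X(\Q^{ab})$ which are fixed by $\Z_p^\times$, satisfy $\psi_p(b)=\tilde p(b)$,
and have a finite orbit under $\psi_{m+1}$. By Lemmas \ref{teich} and \ref{cyclo} they
include the Teichm\"uller points at $p$. They form a Galois-stable set, which is
therefore dense in $X_{\Qb}$. So their preimages are dense in $T$.

Each such preimage has a finite orbit under $z\mapsto z^{m+1}$, so it is a torsion
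point. Write it as $\theta z'$, where $\theta$ has $p$-power order and $z'$ has order
prime to $p$. For $u\in\Z_p^\times$ with $u\equiv1\pmod m$ we have
$\pi(\theta^uz')=\pi(\theta z')$. As the fibres of $\pi$ are bounded, so is the order
of $\theta$. Hence a single $\theta=\theta_p$ occurs for a dense set of $z'$. The
identities \eqref{shift} hold for these $z'$, and so for all $z$.

Now set $\theta=\prod\theta_p$ and $\pi_1(z)=\pi(\theta z)$. The first identity shows
that the coefficients of $\pi_1$ are fixed by every $\Z_p^\times$, so they are
rational. The second then gives $\psi_p\pi_1(z)=\pi_1^{\tilde p}(z^p)=\pi_1(z^p)$.
Replacing $\pi$ by $\pi_1$, which does not change the supports, we obtain
$R\subset\Q[P]$, compatibly with all Adams operations.

Let $R'\subset\Q[P]$ be the ring generated by $R$ and $\Z[P]$. Each $\psi^p$ lifts
Frobenius on $R'$, since it does so on generators. As $R'$ is finite over $R$, the ring
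$R'/pR'$ has dimension $d$. If two Teichm\"uller points of $R'$ have the same reduction
on $\Z[P]$, then they agree on $\Z[P]$ by uniqueness, and hence they are equal. So
$\Spec R'/pR'\to\Spec\F_p[P]$ is injective on $\overline\F_p$-points. Its target is
integral of dimension $d$, so it is dominant. Thus $\Z[P]\cap pR'=p\Z[P]$ for all $p$,
which means that $R'=\Z[P]$.
\end{proof}

In particular, every element of $R$ is Schur-finite in the sense of \cite{MW}. As in
\cite[\S4]{MW}, we now recover the line elements from the series $\lambda_t(x)$.

\begin{Theorem}\label{normal}
Every admissible $\lambda$-ring is isomorphic to $\Z[P]^G$ for a toric pair $(P,G)$,
and this pair is unique up to isomorphism.
\end{Theorem}

\begin{proof}
If $x=\sum c_\mu q^\mu\in R\subset\Z[P]$, then
\[
\lambda_t(x)=\prod(1+q^\mu t)^{c_\mu}.
\]
This series has coefficients in $F=\Frac R$. So any $F$-embedding of $\Q(M)$ into
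$\overline F$ permutes its zeros and poles, and hence permutes the $q^\mu$ with $\mu$
in the support of $x$. These elements generate $\Q(M)$ as $x$ varies. Therefore
$\Q(M)/F$ is Galois, and its group $G$ acts faithfully on $P$.

Let $\bar P$ be the saturation of $P$ in $M$. The ring $\Z[\bar P]^G$ contains $R$,
lies in $F$, and is integral over $R$ by Lemma \ref{fatou}. As $R$ is normal,
$R=\Z[\bar P]^G$. Every element of $\bar P$ is in the support of its orbit sum, so
$\bar P=P$.

For uniqueness, let $R=\Z[P]^G$ for any toric pair. Then $P$ is the submonoid of
$\overline F^\times$ consisting of the elements $-1/\tau$, where $\tau$ is a zero or
pole of some $\lambda_t(x)$. The group $G$ is the Galois group over $F$ of the field
that they generate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A $\lambda$-ring with underlying ring $\Z[x_1,\dots,x_n]$ is admissible. By Theorem
\ref{normal} it determines a unique toric pair, and by Proposition \ref{comb}(b) this
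pair comes from a unique equivalence class of Cartan data.
\end{proof}

\begin{Corollary}
If $R$ is admissible and $R\otimes\Q$ is regular, then the underlying ring of $R$ is
$\Z[x_1,\dots,x_a,y_1^{\pm1},\dots,y_b^{\pm1}]$ for some $a$ and $b$.
\end{Corollary}

\begin{proof}
By Theorem \ref{normal}, Proposition \ref{comb}(a) and Lemma \ref{lorenz}, we have
$R\cong\Z[P_+]$. A smooth affine toric variety has monoid $\N^a\times\Z^b$.
\end{proof}

\begin{Remark}
The hypothesis on primes cannot be dropped from Theorem \ref{normal}. In the binomial
ring $\Z[1/2]$, the series $\lambda_t(1/2)=(1+t)^{1/2}$ is not rational.
\end{Remark}

\section{Projective $\Lambda$-schemes}

In this section $X$ is a connected, smooth, projective $\Lambda$-scheme over $\Z$. We
use two results of Borger \cite[0.1, 0.2]{B}: the Hodge numbers $h^{i,j}$ of $X_\C$
vanish for $i\ne j$, and there is a $\Lambda$-morphism $e:\Spec\Z\to X$.

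\begin{Theorem}\label{proj}
There is a toric pair $(P,G)$, with $G$ generated by reflections and with a
$G$-invariant grading on $P$, such that $X\cong\Proj\Z[P]^G$ as a $\Lambda$-scheme. The
underlying scheme of $X$ is the toric scheme $\Proj\Z[P_+]$.
\end{Theorem}

\begin{proof}
The fibres of $X$ are geometrically irreducible, so $\Pic X=\Pic X_\Q$. As
$h^{0,1}=0$, the numerically trivial classes form a finite group. If $\cL$ is ample,
then $\psi_p^*\cL\otimes\cL^{-p}$ is trivial on $X_{\F_p}$, and hence numerically
trivial. Replacing $\cL$ by a power, we obtain isomorphisms $\psi_p^*\cL\cong\cL^p$ for
all $p$. We normalize them by a trivialization of $e^*\cL$. Since an isomorphism of
line bundles on $X$ or $X_{\F_p}$ is determined by its restriction to $e$, they commute
with each other and reduce to the canonical isomorphisms modulo $p$. Thus
$R=\bigoplus H^0(X,\cL^k)$ is an admissible $\lambda$-ring, in which $\psi^n$
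multiplies degrees by $n$. By Theorem \ref{normal}, $R=\Z[P]^G$.

Let $v$ be an extension to $\Q(M)$ of the valuation on $\Frac R$ given by the lowest
degree. It is trivial on the subfield $F_0$ of homogeneous fractions of degree $0$, and
so on all elements algebraic over $F_0$. If $x\ne0$ is homogeneous of degree $k$, the
rational function $\lambda_{t/x}(x)$ has its power series coefficients in $F_0$. Its
zeros and poles $-x/q^\mu$ are therefore algebraic over $F_0$. Hence $v(q^\mu)=k$ for
every $\mu$ in the support of $x$. So $\deg\mu=v(q^\mu)$ is a $G$-invariant grading of
$P$ which induces the grading of $R$.

The cone $\Spec R\otimes\Q$ is smooth away from its vertex. So $G$ is generated by
reflections, by Proposition \ref{comb}(a). The roots have degree $0$, so the
isomorphism of Lemma \ref{lorenz} preserves the grading.
\end{proof}

\begin{Corollary}
Up to isomorphism, the $\Lambda$-structures on $\mathbb P^n_\Z$ correspond to the
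equivalence classes of Cartan data of size $n+1$ whose rows have sum zero. In
particular they are finite in number.
\end{Corollary}

\begin{proof}
We may take $\cL=\mathcal O(1)$ above, so that $R=\Z[x_0,\dots,x_n]$. The Frobenius
congruence determines the sign of $\psi_p^*\cL\cong\cL^p$ for odd $p$, and the two
signs for $p=2$ are exchanged by $x_i\mapsto-x_i$. So the graded $\lambda$-ring $R$
depends only on the $\Lambda$-scheme. It is some $R_A$, with all $e_j$ of degree $1$.
This grading is $G$-invariant just when the rows of $A$ have sum zero. In that case all
entries of $A$ lie between $-2$ and $2$.
\end{proof}

For example, there are two $\Lambda$-structures on $\mathbb P^1$ and six on
$\mathbb P^2$.

We conclude with the $\F_1$-points of $X$, that is, the $\Lambda$-morphisms
$\Spec\Z\to X$. Their number is usually not the Euler characteristic. Borger showed
that counting only the points whose complement is a $\Lambda$-subscheme corrects this
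for the toric structures, but not for the Chebyshev structure on $\mathbb P^1$.

\begin{Corollary}
Fix a prime $p$. Then $\chi(X(\C))$ is the number of $\F_1$-points of $X$ at which $p$
is not an eigenvalue of the differential of $\psi_p$.
\end{Corollary}

\begin{proof}
Set $Y=\Proj\C[P]$. Its torus orbits $T_\tau$ are indexed by the non-zero faces $\tau$
of $C$, and $X_\C$ is the union of the $T_\tau/G_\tau$, one for each $G$-orbit of
faces. Here $G_\tau$ is the stabilizer of $\tau$. The map $\psi_n$ acts on $T_\tau$ as
the $n$th power. A point of $T_\tau/G_\tau$ fixed by all $\psi_n$ is the image of a
torsion point, and hence of the identity $e_\tau$. The $e_\tau$ are defined over $\Z$,
so their images are exactly the $\F_1$-points.

The group $G_\tau$ is also the stabilizer of a point in the relative interior of
$\tau$, so it is generated by reflections. Let $V=H^1(T_\tau,\C)$. For a reflection
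group, the invariants of $\bigwedge^iV$ are $\bigwedge^i(V^{G_\tau})$; see
\cite{Sol}. Hence $\chi(T_\tau/G_\tau)$ is $1$ if $V^{G_\tau}=0$, and is $0$ otherwise.

Let $J$ be the ideal of $T_\tau$ in the completed local ring of $Y$ at $e_\tau$. It is
generated by monomials, so $\psi^p(J)\subset J^p$. Thus $\psi^p$ is nilpotent on the
image of $J^{G_\tau}$ in the cotangent space of $X$. The quotient by this image is the
cotangent space of $\C[[V]]^{G_\tau}$, and $\psi^p$ acts on invariants of degree $k$ as
$p^k$. So $p$ is an eigenvalue just when $V^{G_\tau}\ne0$. The result follows by
summing over the orbits of faces.
\end{proof}

\end{document}
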